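\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\st}{\mathrm{st}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ord}{ord}

\newtheorem{theo}{Theorem}[section]
\newtheorem*{theom}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newtheorem{expl}[theo]{Example}

\begin{document}

\title{The Severi problem on irrational ruled surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the irreducible components of the varieties of curves of given class and geometric genus on two families of surfaces: all ruled surfaces over an elliptic curve, for classes of anticanonical degree at least $9$, and ruled surfaces with invariant $e\geq 2h+1$ over a curve of genus $h\geq1$, for all classes. In every genus, a component is determined by the image of the fundamental group. This applies to the surfaces attached to tropical M\"obius strips and to the $\delta$-constant strata of the Hitchin base.
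\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Setting}

\subsubsection{Ruled surfaces}
Let $S\to B$ be a $\PP^1$-bundle over a smooth projective complex curve of genus $h\geq 1$. We write $F$ for a fiber, $K$ for the canonical class, and $-e$ for the smallest self-intersection of a section, as in \cite[V.2]{Hart}. For a nef numerical class $\beta$ we set
$$d=\beta\cdot F,\qquad n=-K\cdot\beta,$$
and we assume $d\geq1$.

For $h=1$, curves on such surfaces have been counted by tropical methods. Blomme \cite{Bl} treats the completions of line bundles. Blomme and Schleis \cite{BS} treat the two surfaces attached to tropical M\"obius strips: $\CC M_0$, which completes a $2$-torsion line bundle, and $\CC M_1\simeq\Sym^2B$, which has $e=-1$. In this paper we study the families in which the counted curves move.

\subsubsection{Severi varieties}
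The \emph{Severi variety} $V_g(\beta)$ parametrizes the integral curves of class $\beta$ and geometric genus $g$. Its components have dimension $n+g-1$, and the \emph{Severi problem} is to list them. Harris \cite{Ha} proved irreducibility for the plane, Tyomkin \cite{Ty} for Hirzebruch surfaces, and Christ, He and Tyomkin \cite{CHT} for the plane in any characteristic. On other surfaces, topological invariants can separate components. See \cite{LT} for toric surfaces and \cite{Za} for primitive classes on abelian surfaces.

On an irrational ruled surface there is an obvious invariant. The normalization $C$ of a curve maps to $B$, and we can take the maximal \'etale cover $B'\to B$ through which it factors. This records the image of $\pi_1(C)$ in $\pi_1(S)$. We call the curve \emph{primitive} if $B'=B$.

Earlier results on components concern the two ends of the range of genera. Bujokas \cite{Bu} describes the components in terms of $B'$ for $S=B\times\PP^1$ with $h=1$, when $n\geq 4g-2$. In that range the Severi variety dominates a Hurwitz space, whose components are known by Gabai and Kazez \cite{GK}. Keilen \cite{Ke} proves irreducibility for $e\leq0$ when the number of nodes is small compared with $(\beta-K)^2$. Nonemptiness, dimension and singularities are studied in \cite{CDGK} for $\Sym^2B$ and its blow-ups, where irreducibility is left as a question, and in \cite{CCZ} for the Atiyah surface.

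\subsection{Results}

We work under either of the following assumptions:
\begin{enumerate}[label=(\Alph*)]
\item $h=1$ and $n\geq 9$, with $S$ arbitrary;
\item $e\geq 2h+1$, with $\beta$ arbitrary.
\end{enumerate}
Neither $B$ nor $S$ is assumed general, and there is no restriction on $g$. We set $r=g-1-d(h-1)$, so that $C\to B$ has $2r$ branch points, and $\nu=n+d(2h-2)$.

\subsubsection{Irreducible components}
Our main result is that $B'$ is the only invariant.

\begin{theom}[\ref{thm-components}]
Assume (A) or (B). The irreducible components of $V_g(\beta)$ are in bijection with the connected \'etale covers of $B$ whose degree $c$ divides $d$ and satisfies
$$c=d\ \text{ if } r=0,\qquad\qquad 2r\leq\nu\left(\frac dc-1\right)\ \text{ if } r>0.$$
\end{theom}

In particular the primitive curves, when they exist, form one irreducible family. Its monodromy acts on the nodes as the full symmetric group (Theorem \ref{thm-primitive}).

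Some lower bound on $n$ is necessary in (A), since the statement fails for $n=4$ (Example \ref{ex-hyp}). We do not claim that our bounds are optimal. The cases not treated here are $h=1$ with $e\leq2$ and $n\leq8$, and $h\geq2$ with $e\leq 2h$.

\subsubsection{M\"obius strips and spectral curves}
In the notation of \cite{BS}, the class $aE+bF$ on $\CC M_0$ or $\CC M_1$ has $d=2a$ and $n=2b$. For $2b\geq9$ and $g\geq2$, its Severi variety thus has exactly
$$\sum_{\substack{c\mid 2a\\ g-1\leq b(2a/c-1)}}\sigma_1(c)$$
components, where $\sigma_1$ is the sum of divisors.

Next, let $L$ be a line bundle of degree $e\geq2h+1$ on $B$. The Hitchin base $\bigoplus_{i=1}^dH^0(B,L^i)$ parametrizes spectral curves in the total space of $L$. Its locus of integral curves is stratified by the $\delta$-invariant, and these strata are central in the work of Ng\^o \cite{Ngo}. Here $\nu=de$ and $2r=ed(d-1)-2\delta$. So for $\delta<ed(d-1)/2$, the components of the $\delta$-stratum correspond to the connected \'etale covers of degree $c\mid d$ with
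$$\delta\geq\frac{ed^2}{2}\left(1-\frac1c\right).$$

\subsubsection{Degeneration statements}
We follow the plan of \cite{Ha}: first degenerate each component to curves of smaller genus, then compute a monodromy group. The first step is the main one, since limits of integral curves can be non-reduced. We give two arguments for it.

Under (B), we suppose that a component has no degeneration and allow its curves one more pole. Grothendieck's connectedness theorem shows that the larger family has no degeneration either. After enough poles, the family dominates a Hurwitz space, which gives a contradiction.

Under (A), we split off an elliptic curve as in \cite{CH,Bu}. The limit contains an \'etale cover of this curve and may be obstructed. We use translations to bring together the nodes on that cover, and then argue by induction on the genus.

\subsection{Structure}
Section \ref{sec-families} collects facts on covers and families of curves. Section \ref{sec-standard} treats curves with few branch points and computes their monodromy. The degeneration statements are proved in Sections \ref{sec-spectral} and \ref{sec-elliptic}. They are applied to the components in Section \ref{sec-components}.

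\section{Families of curves on ruled surfaces}\label{sec-families}

\subsection{Covers of the base}

A finite map $f:C\to B$ from a connected nodal curve is \emph{primitive} if it factors through no non-trivial \'etale cover. Smoothing nodes does not change the maximal \'etale subcover.

\begin{theo}[{\cite{GK}, see \cite[Theorem 1.3]{Bu}}]\label{thm-GK}
For $d\geq2$ and $r\geq1$, the primitive simply branched covers of $B$ of degree $d$ with $2r$ branch points form an irreducible family.
\end{theo}

The deformation space of a cover with smooth source is the product of those of its ramification points. It is smooth, and simply branched covers are dense in it. For a primitive simply branched cover $f$, the transpositions generate a transitive group, since their orbits define an \'etale subcover. The monodromy group is therefore $\mathfrak S_d$. Hence $f$ has no intermediate cover, and the curve $\Theta_f$ of unordered pairs of distinct points in a fiber of $f$ is irreducible.

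\begin{expl}\label{ex-cyclic}
Take a connected cyclic \'etale cover of $B$ of degree $d$, with generator $\tau$, and glue $x$ to $\tau x$ for $r$ general points $x$. The result is an integral nodal primitive cover. It is a limit of the covers in Theorem \ref{thm-GK}.\hfill$\lozenge$
\end{expl}

\subsection{Parametrized curves}

A curve is \emph{horizontal} if it dominates $B$. For a map $\Gamma\to S$ we write $n(\Gamma)$ for the degree of $-K$ on $\Gamma$. Our surfaces are of two kinds.

\begin{itemize}[label=$\ast$]
\item If $e\geq1$, then $e>2h-2$, so $S$ is the completion of a line bundle $L$ of degree $e$ by a section $D_\infty$. \emph{We only consider curves not containing $D_\infty$.} A horizontal map from a smooth curve is a cover $f$ together with a meromorphic section $s$ of $f^*L$. The polar divisor $Y$ of $s$ has degree $k=\beta\cdot D_\infty$, and
$$n=d\lambda+2k,\qquad\text{where }\lambda=e-2h+2.$$
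\item If $e\leq0$, then $h=1$, the class $-K$ is nef, and $S$ is the bundle of lines in a semistable bundle $\E$. A horizontal map is given by $f$, a line bundle $G$, and a nowhere vanishing section $s$ of $W=G^{-1}\otimes f^*\E$ up to scale. The bundle $W$ is semistable of degree $n$.
\end{itemize}

We identify integral curves with their normalization maps, and call a map \emph{birational} if it is so onto its image. The following estimates are standard. See \cite[\S2]{CH}, \cite{Va} and \cite{DS}, and \cite{DH} for the last one in the plane.

\begin{lem}\label{lem-dim}
Consider maps $\varphi:C\to S$ from smooth connected curves of genus $g$, of class $\beta$, with $n\geq1$.
\begin{enumerate}[label=$(\roman*)$]
\item Every component $V$ of the space of birational maps has dimension $n+g-1$.
\item Let $D$ be a smooth curve. Birational maps for which $\varphi^{-1}(D)$ consists of $p$ points depend on at most $-(K+D)\cdot\beta+g-1+p$ parameters, provided $-(K+D)\cdot\beta+p\geq1$.
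\item If $n\geq2$, a general member of $V$ is transverse to a given curve and avoids a given finite set. If $n\geq4$, it is nodal.
\item Horizontal maps that cover the normalization of their image with degree $\mu\geq2$ and total ramification $\rho<n$ depend on fewer than $n+g-1$ parameters. The condition on $\rho$ holds if $2g-2<n$.
\item If $n\geq5$, a small loop around a prime divisor of $V$ acts on the nodes trivially or by a transposition.
\end{enumerate}
\end{lem}

\begin{proof}
At a general point of a family of birational maps, the tangent space injects into $H^0(N')$, where $N'$ is the normal sheaf modulo torsion. Its degree is $2g-2+n-z$, where $z$ is the number of zeros of $d\varphi$. Together with the lower bound from deformation theory, this gives $(i)$ and $(iii)$. At a branch of multiplicity $l$ with contact order $m$ along $D$, the sections vanish to order at least $m-l$. This gives $(ii)$.

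For $(iv)$, let $n'$ and $g'\geq1$ be the invariants of the image. There are at most $n'+g'-1+\rho$ parameters, while $n+g-1=\mu(n'+g'-1)+\rho/2$. The difference is at least $(n-\rho)/2$. Moreover $\rho\leq2g-2$.

For $(v)$, take a general point of the divisor. The dimension forces $z\leq1$. If $z=1$, the tangent space is all of $H^0(N')$, which separates subschemes of length $3$. A pair of tangent branches, a non-ordinary cusp, or a second branch through the cusp would each impose a condition on such a subscheme, so none of these occurs. If $z=0$, the tangent space is a hyperplane in $H^0(N')$, which separates subschemes of length $4$. So at most one pair of branches is tangent, and their contact order is two. Only such a pair can permute nodes, and it involves two of them.
\end{proof}

\begin{rem}\label{rem-cover}
Let $B'\to B$ be \'etale of degree $c$ and let $S'=S\times_BB'$. A component with maximal \'etale subcover $B'$ is the image of a primitive component on $S'$. The latter has degree $d/c$ and the same $n$, $\nu$ and $r$. Conversely, a general member of a component on $S'$ maps birationally to $S$, by Lemma \ref{lem-dim}$(iv)$ with $\rho=0$. Assumptions (A) and (B) pass to $S'$.\hfill$\blacklozenge$
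\end{rem}

\subsection{Stable limits}

For a component $V$ of $V_g(\beta)$, let $\overline V$ be its closure in the Hilbert scheme and $M(V)$ its closure in the space of stable maps. Near a stable map with a node $x$, the locus where $x$ persists is given by one equation $t_x=0$.

\begin{defi}
A stable map is \emph{clean} if its image cycle is reduced and all its components have $n>0$. A node is \emph{horizontal} if both its branches are. A \emph{nodal divisor} of $V$ is a prime divisor of $M(V)$ whose general point is clean, irreducible and has one node.
\end{defi}

\begin{lem}\label{lem-clean}
\begin{enumerate}[label=$(\roman*)$]
\item A clean map is a limit of birational maps with smooth source.
\item Let $x$ be a node of a clean map in $M(V)$. Then $M(V)$ has a prime divisor through this map whose general point is clean and has $x$ as its only node. The normalized components of that point are general and independent in their Severi varieties.
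\item Let $X\subset S$ be a nodal curve whose components have $n>0$. Its nodes can be smoothed independently. If $X\in\overline V$, then $V$ is obtained by smoothing a set $J$ of nodes, and $\overline V$ contains the smoothings of all subsets of $J$.
\end{enumerate}
\end{lem}

\begin{proof}
Being clean is an open condition. By Lemma \ref{lem-dim}$(i)$, clean maps with $j$ nodes depend on at most $n+g-1-j$ parameters. The space of stable maps has dimension at least $n+g-1$ at each point. This gives $(i)$ and $(ii)$. Part $(iii)$ holds because the normal bundle of the normalization of $X$ has no $H^1$.
\end{proof}

To count parameters for other stable maps, we declare some non-contracted components to be \emph{main}. Unless stated otherwise, these are the components with $n>0$. A \emph{cluster} is a connected component of the union of the remaining components and of all nodes. A cluster $U$ has arithmetic genus $\gamma_U$ and is attached to $v_U$ branches of main components. For a node between two main branches, $\gamma_U=0$ and $v_U=2$. If $g_j$ are the geometric genera of the main components, then
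\begin{equation}\label{eq-genus}
g-1=\sum_j(g_j-1)+\sum_Uc_U,\qquad c_U=\gamma_U+v_U-1.
\end{equation}
By stability, a cluster mapping to a point has $c_U\geq1$. Equality holds only for a node, or for a curve of arithmetic genus one attached at one point.

\begin{lem}\label{lem-tail}
Let $Z$ be a connected subcurve of arithmetic genus one of a stable map $\varphi$. Let $w$ be a holomorphic function near $\varphi(Z)$ that vanishes on $\varphi(Z)$. Suppose that a deformation smooths all nodes of $Z$, and exactly one of the nodes joining $Z$ to the rest of the curve. Then $w\circ\varphi$ is not a local coordinate on the other branch of that node.
\end{lem}

\begin{proof}
Normalize the family along the persisting nodes. If $w\circ\varphi$ were a local coordinate, the part of a nearby fiber close to $Z$ would be a surface of genus one mapping properly to a disc with degree one.
\end{proof}

\section{Curves with few branch points}\label{sec-standard}

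In this section $d\geq2$.

\subsection{Standard curves}

A primitive curve is \emph{standard} if $H^1(f^*L(Y))=0$ when $e\geq1$, and if $H^1(W)=0$ when $e\leq0$. Let $V^\st_r$ be the family of standard curves with $2r$ branch points. It is open in a vector bundle or a projective bundle over an open subset of the space of pairs $(f,Y)$ or $(f,G)$. By Theorem \ref{thm-GK}, it is irreducible or empty.

\begin{prop}\label{prop-small}
Let $h=1$.
\begin{enumerate}[label=$(\roman*)$]
\item If $n\geq9$ or $e\geq1$, there is exactly one primitive component of genus $2$. It has a nodal divisor.
\item If $n\geq9$, the primitive curves of genus $2$ and $3$ form the families $V_1^\st$ and $V_2^\st$. The latter has a nodal divisor whose normalizations are the general members of the former.
\end{enumerate}
\end{prop}

\begin{proof}
If $n\geq9$, the slope of $W$, or the degree $de+k$ of $f^*L(Y)$, exceeds $4$. So all primitive curves of genus at most $3$ are standard. If $e\geq1$ and $g=2$, the same holds unless $(d,e,k)=(2,1,0)$. In that case the arithmetic genus is $2$, and $V_2(\beta)$ is open in an affine space.

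Let $B'\to B$ be cyclic \'etale of degree $d$ with generator $\tau$. The surface $S'$ has sections of square $n$, because the pullback of $L$ is non-special if $e\geq1$, and $W$ is globally generated if $e\leq0$. A general such section $X'$ maps birationally to $S$. It meets $\tau X'$, since $X'\cdot\tau X'=n$. Gluing the corresponding two points of $X'$ gives a clean, irreducible, primitive map of arithmetic genus $2$. Lemma \ref{lem-clean} now gives $(i)$.

For $(ii)$, smooth one of the $n(d-1)/2-1$ nodes of a general member of $V_1^\st$.
\end{proof}

\begin{prop}\label{prop-chain}
Assume (B). A general primitive cover with two branch points satisfies $H^1(f^*(L(-q)))=0$ for all $q\in B$. The family $V_1^\st$ is non-empty, and it lies in the closure of $V_r^\st$ for $1\leq r\leq d-1$.
\end{prop}

\begin{proof}
As $e-2>2h-2$, the pullback of $L(-q)$ to an \'etale cover is non-special and separates the points of every fiber. The vanishing therefore holds for all $q$ on the cover of Example \ref{ex-cyclic} with one node, and hence on nearby covers.

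For general $f$, the space $H^0(f^*L)/H^0(L)$ then has dimension $(d-1)(e-h+1)-1$, which exceeds $r-1$. A section that does not come from $B$ is birational, so it separates a general pair in $\Theta_f$. Thus $r-1$ general pairs impose independent conditions on $H^0(f^*L)$, and some birational section satisfies them. The curve obtained by gluing these pairs has $H^1(f^*L)=0$. For general $Y$, a general section of $f^*L(Y)$ on it gives a clean map, whose smoothings lie in $V_r^\st$.

The choice of the pairs adds $r-1$ parameters, and the conditions on the section remove $r-1$. These clean maps therefore depend on $\dim V_1^\st$ parameters, and their normalizations are dense in $V_1^\st$.
\end{proof}

\subsection{Monodromy of the nodes}

\begin{prop}\label{prop-monodromy}
Assume (A) or (B). The monodromy of $V_1^\st$ acts on the nodes of a general member as the full symmetric group.
\end{prop}

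\begin{proof}
We may assume that there are nodes. Fix a general pair $(f,Y)$ or $(f,G)$, and let $\Pi$ be the vector space of sections $s$. Let $\{x,y\}\in\Theta_f$, away from $Y$ if $e\geq1$. Evaluation at $x$ and $y$ is surjective on $\Pi$. Under (B) this follows from Proposition \ref{prop-chain}. Under (A) it holds because $C$ has genus $2$ and the slope exceeds $4$.

The sections for which $x$ and $y$ have the same image thus form an irreducible hypersurface $\Pi_{x,y}$. It is the hyperplane $s(x)=s(y)$, or the rank $4$ quadric $s(x)\wedge s(y)=0$. As $\Theta_f$ is irreducible, so is the incidence variety. Hence the monodromy over $\Pi$ is transitive on the nodes.

This group is generated by small loops around prime divisors of $\Pi$. The $\Pi_{x,y}$ are not all equal, since a general section has a node. The non-birational sections lie in all of them, so they have codimension at least two. A divisor along which a fiber splits off has as general member the union of a general fiber and a general standard curve of class $\beta-F$. This curve is nodal, so the loop acts trivially. As $(f,Y)$ or $(f,G)$ varies, any other divisor sweeps out a divisor of $V_1^\st$, and Lemma \ref{lem-dim}$(v)$ applies because $n\geq6$.

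A transitive group generated by transpositions is the full symmetric group.
\end{proof}

\section{Degeneration of spectral curves}\label{sec-spectral}

In this section we assume (B), so $\lambda\geq3$. We fix $d$ and $g$ with $r>0$.

\begin{theo}\label{thm-degB}
For every component $V$ of $V_g(\beta)$, the space $M(V)$ contains a clean map with a horizontal node.
\end{theo}

\subsection{Curves with fixed poles}

Let $P\subset B$ be a set of $k$ points and let
$$A(P)=\bigoplus_{i=1}^dH^0(B,L^i(P)).$$
Through the equation $x^d+a_1x^{d-1}+\dots+a_d=0$, this space parametrizes the divisors of class $\beta$ that meet $D_\infty$ transversally at the points over $P$. The only fibers that such a divisor can contain are those over $P$, with multiplicity one. The group $\CC^*$ acts on $A(P)$ with weights $1,\dots,d$.

Let $\Sp(P)$ be the space of the following data:
\begin{itemize}[label=$\ast$,noitemsep]
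\item a cover $f:C\to B$ of degree $d$, with $C$ smooth, connected and of genus $g$;
\item a point $y_p\in f^{-1}(p)$ for each $p\in P$;
\item a birational section $s$ of $f^*L(Y)$, where $Y=\sum y_p$.
\end{itemize}
We allow $s$ to have no pole at $y_p$. The associated stable map then has the fiber over $p$ attached at $y_p$. The characteristic polynomial of $s$ defines a quasi-finite map $\chi:\Sp(P)\to A(P)$. The covers depend on $2r$ parameters, so by Riemann--Roch every component of $\Sp(P)$ has dimension at least
$$N=d\lambda+k+g-1.$$
We say that a component \emph{degenerates} if its closure among stable maps contains a clean map with a horizontal node.

Fix $q\in B\setminus P$. Let $R$ be the ramification divisor of $f$, and $R_q$ its part over $q$. Let $\kappa$ be the divisor with coefficient $\ord df$ over $P$, zero over $q$, and $\min(\ord df,\ord ds)$ elsewhere. We set
$$\N=f^*L(Y+R-R_q-\kappa).$$
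We also use this notation when $C$ is disconnected. Consider a component of $C$ of genus $g_a$ and degree $d_a$, with $k_a$ points of $Y$ and $p_a$ points over $q$. There $\N(\kappa)$ has degree $2g_a-2+d_a(\lambda-1)+k_a+p_a$. Since $\lambda\geq3$, the bundle $\N(\kappa)$ is non-special and very ample, with
\begin{equation}\label{eq-E}
h^0(\N(\kappa))=E(C):=\sum_a\big(d_a(\lambda-1)+k_a+p_a+g_a-1\big).
\end{equation}
Moreover,
\begin{equation}\label{eq-sep}
\deg\kappa\leq1\quad\Longrightarrow\quad H^1(\N(-f^*q))=0.
\end{equation}

\begin{lem}\label{lem-tangent}
At a general point of a family of such data, with $C$ possibly disconnected, the tangent space injects into $H^0(\N)$. If two points over $q$ have the same image in $S$ along the family, the resulting sections take equal values at them. If a branch over $q$ is singular along the family, their derivative vanishes there.
\end{lem}

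\begin{proof}
Take the derivative $\dot s$ of $s$ with the point of $B$ held fixed. It determines the derivative of $\chi$, which is generically injective. Near a ramification point we may write $f=z_0(\varepsilon)+t^m$, and then
$$\dot s=\partial_\varepsilon s-\dot z_0\,\frac{\partial_ts}{mt^{m-1}}.$$
Over $P\cup\{q\}$ we have $\dot z_0=0$. All the claims follow.
\end{proof}

In particular, let $V$ be a component of $\Sp(P)$ and let $q$ be general. Then $\dim V=N$, and a general member of $V$ has all its poles and has $\kappa=0$.

\subsection{Adding a pole}

We now work in $\Sp(P\cup\{q\})$ and write $y=y_q$. We keep $Y=\sum_{p\in P}y_p$ in the definition of $\N$, and call a point \emph{regular} if $H^1(\N)=0$. Let $\Pc_i$ be the set of regular points at which $f$ has ramification index at least $i$ at $y$. Let $\T_i\subset\Pc_i$ be the subset where $s$ has no pole at $y$. Forgetting $y$ maps $\T_i$ to $\Sp(P)$.

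\begin{lem}\label{lem-smooth}
Regularity is an open condition. The spaces $\Pc_i$ and $\T_i$ are smooth, of dimensions $N+2-i$ and $N+1-i$. The space $\Sp(P)$ is smooth at the image of every point of $\T_1$.
\end{lem}

\begin{proof}
The marked covers with index at least $i$ at $y$ form a smooth stack of dimension $2r+1-i$. Deform $f$ only near its ramification points outside $P\cup\{q\}$. Such first order deformations are given by local vector fields $\xi$ with poles bounded by $R$. The obstruction to lifting $s$ is the class of the principal parts of $\xi\cdot ds$. These classes span a subspace of $H^1(f^*L(Y))$ with quotient $H^1(\N)$.

Regularity means that they span everything, which is an open condition. They then also span $H^1(f^*L(Y+y))$. So each of the spaces in the statement is cut out transversally.
\end{proof}

Let $U$ be a component of $\Pc_i$ or $\T_i$, and let $\widehat U$ be the normalization of $\overline{\chi(U)}$ in the function field of $U$. It is a normal affine cone with a single vertex. By Zariski's main theorem, it contains $U$ as a $\CC^*$-invariant open subset. We call $U$ \emph{full} if $\widehat U\setminus U$ has codimension at least two.

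\begin{lem}\label{lem-full}
Let $V$ be a component of $\Sp(P)$ that does not degenerate. Every component $T$ of $\T_i$ lying over $V$ is full.
\end{lem}

\begin{proof}
Suppose that $\widehat T\setminus T$ has a component $\Sigma$ of dimension $N-i$. Choose an irreducible family of stable limits dominating $\Sigma$, and take a general member. Here we regard the points of $T$ as curves in $A(P)$ with a marked point $y$, so the limit does not contain the fiber over $q$. Take the horizontal components as main components, and let $\Gamma$ be their normalization. Let $j$ be the number of fibers in the limit, so that $\Gamma$ has $k-j$ poles.

The point $y$ specializes either to a cluster with $v$ branches, which maps to a point of $S$, or to a smooth point, in which case we put $v=1$. The ramification indices of these $v$ branches add up to at least $i$. Hence $\deg R_q\geq i-v$ on $\Gamma$. By \eqref{eq-genus},
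\begin{equation}\label{eq-count}
E(\Gamma)\ \leq\ N-i+1-j-\Big(\sum_Uc_U-(v-1)\Big)\ \leq\ N-i+1 .
\end{equation}

Suppose that $\Gamma\to S$ is not birational. Passing to the normalization of the reduced image does not increase any of the sums $\sum k_a$, $\sum p_a$ and $\sum(g_a-1)$ in \eqref{eq-E}. It lowers $\sum d_a(\lambda-1)$ by at least $2$. Lemma \ref{lem-tangent} then gives $\dim\Sigma<N-i$, which is false. So $\Gamma\to S$ is birational. In the same way $\deg\kappa\leq1$, because $\N(\kappa)$ is very ample.

Let $\sigma$ be the number of singular branches over $q$. Lemma \ref{lem-tangent} imposes $v-1+\sigma$ conditions over $q$, and they are independent by \eqref{eq-sep}. Therefore \eqref{eq-count} gives
$$j+\sum_Uc_U+\deg\kappa+\sigma\leq1.$$

Suppose that $\sum c_U=1$. Then $\Gamma$ is immersed, and there is a single cluster, which maps to a point. By Lemma \ref{lem-tail} it does not have genus one. So it is a horizontal node, and $V$ degenerates, contrary to the assumption.

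Hence $\sum c_U=0$, and the limit is a smooth horizontal curve with at most one fiber attached. By \eqref{eq-sep} it defines a regular point, which lies in $T$. This contradicts the choice of $\Sigma$.
\end{proof}

We use Grothendieck's connectedness theorem \cite[XIII, 2.1]{SGA2} in the following form. Let $H$ be the zero set of a non-zero homogeneous function of positive degree on a normal affine cone. Then any two components of $H$ are joined by a chain of components in which consecutive ones meet in codimension one in $H$.

\begin{prop}\label{prop-up}
Let $V$ be a component of $\Sp(P)$ that does not degenerate. Let $U$ be a component of $\Pc_i$ that contains a component of $\T_i$ lying over $V$. Then $U$ is full, and all of $U\cap\T_i$ lies over $V$.
\end{prop}

\begin{proof}
We use descending induction on $i$. There is nothing to prove for $i>d$.

If $s$ has a pole at $y$ and $f$ has index $m$ there, then $a_m$ has a pole at $q$ and $a_1,\dots,a_{m-1}$ do not. Let $H\subset\widehat U$ be the zero set of the residue of $a_i$ at $q$. It follows that
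$$H\cap U=(\Pc_{i+1}\cup\T_i)\cap U .$$
Call a component of $H$ \emph{good} if it is the closure of one of the following:
\begin{enumerate}[label=(\alph*),noitemsep]
\item a component of $\T_i$ lying over $V$;
\item a component of $\Pc_{i+1}$ containing a component of $\T_{i+1}$ lying over $V$.
\end{enumerate}
There is a good component by assumption. If $H_1$ is good, then $H_1\setminus U$ has codimension at least two in $H_1$. This is Lemma \ref{lem-full} in case (a), and the induction hypothesis in case (b).

Let $H_2$ be another component meeting $H_1$ in codimension one. Then they meet at a point $u\in U$. Since $\Pc_{i+1}$ and $\T_i$ are smooth, one of the two components comes from each, and $u\in\T_{i+1}$.
\begin{itemize}[label=$\ast$]
\item Suppose that $H_1$ has type (a). The component of $\T_{i+1}$ through $u$ lies in both $H_1$ and $H_2$. It therefore lies over $V$, and $H_2$ has type (b).
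\item Suppose that $H_1$ has type (b). By induction $u$ lies over $V$. Since $\Sp(P)$ is smooth at the image of $u$, the whole component of $\T_i$ through $u$ lies over $V$. So $H_2$ has type (a).
\end{itemize}
By the connectedness theorem, all components of $H$ are good. This proves the second claim, and it shows that $\dim(H\setminus U)\leq\dim U-3$.

The set $\widehat U\setminus U$ is a closed cone, and $H\setminus U$ is cut out in it by one homogeneous equation. Hence its dimension is at most $\dim U-2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-degB}]
A general member of a component of $V_g(\beta)$ is transverse to $D_\infty$. So it suffices to show that, for every $P$, every component of $\Sp(P)$ degenerates. Suppose that $V$ does not. For general $q$, a general member of $V$ with a point $y$ over $q$ is regular. Proposition \ref{prop-up} with $i=1$ then gives a full component $U$ of $\Pc_1$. Its closure $V^+$ is a component of $\Sp(P\cup\{q\})$.

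We claim that $V^+$ does not degenerate. Otherwise, an equation $t_x=0$ would cut out a divisor of clean maps with a horizontal node. A clean map is determined by its image up to finitely many choices, so these maps give a divisor in $\overline{\chi(U)}$. The horizontal parts of these curves are not integral of genus $g$, so they are not in $\chi(U)$. This contradicts fullness.

Repeating this step, we may assume $k\geq2g+d$. Then $V$ is open in a vector bundle over a component of the space of marked covers. Apply Theorem \ref{thm-GK} and Example \ref{ex-cyclic} over the maximal \'etale subcover. This shows that the covers in $V$ specialize to an integral nodal cover with no node over $P$. On that cover, $f^*L(Y)$ is non-special and its sections separate a general fiber. A general section therefore extends to nearby covers and gives a clean map with a horizontal node. So $V$ degenerates, a contradiction.
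\end{proof}

\section{Degeneration over an elliptic curve}\label{sec-elliptic}

In this section $h=1$.

\begin{theo}\label{thm-degA}
Assume $g\geq2$, and that $n\geq9$ or $e\geq1$. Every component $V$ of $V_g(\beta)$ has a nodal divisor.
\end{theo}

We write $M=M(V)$, and codimensions are taken in $M$.

\subsection{Flat curves and tame maps}

An integral curve with $n=0$ is called \emph{flat}. Such curves occur only for $e\leq0$. They are smooth, \'etale over $B$ and pairwise disjoint. By \cite{Su,Ma}, there are two cases when $e\leq0$.
\begin{itemize}[label=$\ast$]
\item The flat curves are the reduced fibers of an elliptic fibration $w:S\to\PP^1$. They are the orbits of an elliptic curve $\Lambda\subset\operatorname{Aut}S$. This happens for $e=-1$ and for completions of torsion line bundles.
\item There are at most two flat curves. The group $\Lambda=\operatorname{Aut}^0S$ has dimension two and acts transitively on each of them.
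\end{itemize}
We call the elements of $\Lambda$ \emph{translations}. Maps from curves of genus one onto flat curves depend on at most one parameter, and on none in the second case.

We choose a smooth elliptic curve $D\subset S$ as follows. For $e\geq1$, it is a section disjoint from $D_\infty$. For $e=0$, it is a flat section. For $e=-1$, it is a flat bisection, such as the boundary divisor in \cite{BS}. In these three cases $-(K+D)$ is numerically $D_\infty$, $D$ and $0$, so it is non-negative on the curves we consider.

A main component of a stable map is \emph{simple} if its image has multiplicity one in the image cycle.

\begin{defi}
A stable map is \emph{tame} if the following hold.
\begin{enumerate}[label=(\alph*)]
\item At most one component maps onto a flat curve. This component, denoted by $Z$, is smooth of genus one, and its cluster has $\gamma_U=1$. All other clusters have $\gamma_U=0$.
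\item Non-contracted branches that meet at a node, or that meet the same connected contracted subcurve, have distinct image germs.
\item Every connected subcurve $\Gamma$ with $n(\Gamma)>0$ contains a simple component, or has $p_a(\Gamma)=0$, or dominates $B$ and has $2p_a(\Gamma)-2<n(\Gamma)$.
\end{enumerate}
\end{defi}

Tameness is an open condition. Let $\Sigma\subset M$ be an irreducible family of tame maps of constant topological type. We say that $Z$ is \emph{free} in $\Sigma$ if it varies while the main components stay fixed. In that case, at a general point, $Z$ meets no contracted component and $w$ is unramified on the branches attached to $Z$. By Lemma \ref{lem-tail}, there are then at least two such branches.

By (c) and Lemma \ref{lem-dim}, a main component $\Gamma_j$ depends on at most $n(\Gamma_j)+g_j-1$ parameters. For rational covers of a fiber this is the usual count of branch points. By (b), the positions of the nodes are determined up to finitely many choices. Set $\varepsilon=1$ if $Z$ is free and $\varepsilon=0$ otherwise, and let $\theta$ be the number of moduli of the contracted components. Then \eqref{eq-genus} gives
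\begin{equation}\label{eq-tame}
\codim \Sigma\ \geq\ \sum_Uc_U-\theta-\varepsilon .
\end{equation}
If equality holds, the main components are general and independent, and the horizontal ones are birational.

Every cluster contributes at least $1$ to the right-hand side. A cluster with a contracted component contributes at least $2$. Indeed, it has at most $v_U-3$ moduli if $\gamma_U=0$, and at most $v_U-2$ if it contains $Z$. We obtain the following.

\begin{lem}\label{lem-types}
Let $\Delta\subset M$ be a prime divisor whose general point is tame and singular. Then equality holds in \eqref{eq-tame}, and there is exactly one cluster. It is of one of the following types:
\begin{itemize}[label=$\ast$,noitemsep]
\item a node;
\item a \emph{tail}: $Z$ is attached at one point;
\item a \emph{bridge}: $Z$ is free and attached at two points.
\end{itemize}
\end{lem}

\subsection{Splitting off an elliptic curve}

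The next count follows \cite{CH,Va}. For $B\times\PP^1$, a version of it is in \cite{Bu}.

\begin{prop}\label{prop-split}
If $g\geq2$, then $M$ contains a tame map of the following form. One component $Z$ is an \'etale cover of $D$. The other non-contracted components $\Gamma_j$ are smooth and disjoint, have $n>0$, and have distinct images. They are attached to $Z$ directly or through contracted rational trees.

If $e\leq0$ and the dual graph is a tree, then all the $\Gamma_j$ are simple and nothing is contracted.
\end{prop}

\begin{proof}
\textbf{Step 1: A divisor of limits.}
Let $m=D\cdot\beta$. Some member of $\overline V$ contains $D$. For $e\geq1$, use the $\CC^*$-action. For $e\leq0$, suppose the contrary. Then $X\mapsto X\cap D$ is a morphism $\overline V\to\Sym^mD$. Its fibers lie in finitely many affine spaces, because $\operatorname{Pic}^0S\to\operatorname{Pic}^0D$ is finite. So the morphism is finite, which contradicts $\dim V>n\geq m$.

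Take the closure of the graph of $X\mapsto X\cap D$. At a point $(X,Q)$ of it, the equation of $X$ restricts on $D$ to a scalar multiple of the equation of $Q$. The condition $D\subset X$ is therefore one equation, and it defines a locus of dimension $n+g-2$. Let $\varphi$ be a general member of a family of stable limits dominating a component of this locus.

\smallskip
\textbf{Step 2: Parameters for $X$.}
In this proof, the main components are those with $n>0$ that do not map to $D$. Let $\Gamma_j$ be their normalizations, with $p_j$ points over $D$, and set
$$E_D(\Gamma_j)=-(K+D)\cdot\Gamma_j+g_j-1+p_j.$$
Suppose that $\Gamma_j$ covers the normalization $\Gamma'$ of its image with degree $\mu$. The Riemann--Hurwitz formula away from $D$, together with $p_j\geq p'$, gives
$$E_D(\Gamma_j)-E_D(\Gamma')\geq(\mu-1)\big(-(K+D)\cdot\Gamma'+g'-1+p'/2\big).$$
The last factor is positive, except that it vanishes for a fiber when $D\cdot F=2$. Also $E_D(\Gamma')\geq1$.

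By Lemma \ref{lem-dim}$(ii)$, the images of the $\Gamma_j$ thus depend on at most $\sum E_D(\Gamma_j)$ parameters. Equality requires the images to be distinct, general and independent. It also requires each $\Gamma_j$ to be birational, or to be a rational cover of a fiber totally ramified over two points of $D$. Each cluster mapping onto a flat curve other than $D$ adds at most one parameter.

\smallskip
\textbf{Step 3: Parameters for $Q$.}
For a cluster $U$ mapping onto $D$, let $Q_U$ be the part of $Q$ that specializes to $U$, and let $m_U\geq1$ be its degree. The rest of $Q$ is determined by $X$ up to finitely many choices.

Pull $\O(D)$ back to a smoothing of $\varphi$, restrict it to the components of $U$, and take norms to $D$. The terms from the nodes inside $U$ cancel, and we get
$$Q_U\sim\deg(U/D)\,D|_D+\sum_xm_x\,\varphi(x).$$
Here $x$ runs over the attached branches and $m_x$ is the contact order with $D$. So $Q_U$ adds at most $m_U-1$ parameters. Finally, with sums over the clusters mapping onto $D$,
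$$\sum_jp_j\leq m-\sum m_U+\sum v_U.$$
Equality means that all other branches over $D$ are transverse to it.

\smallskip
\textbf{Step 4: Comparison.}
Adding these bounds and using \eqref{eq-genus}, we find
$$n+g-2\ \leq\ n+g-1-\sum_{U\text{ onto }D}\gamma_U-\sum_{U\text{ onto another flat curve}}(c_U-1)-\sum_{U\text{ to a point}}c_U .$$
The first sum is non-empty and its terms are positive. The terms of the second are non-negative, and those of the third are positive. So all the bounds are equalities, no cluster maps to a point, and exactly one cluster maps onto $D$. That cluster has genus one. Any other cluster would be a curve of genus one attached at one point and moving freely, which Lemma \ref{lem-tail} excludes. This gives the stated form.

For tameness, only (c) needs comment. Consider a connected subcurve with no simple component. If it does not contain $Z$, it has arithmetic genus zero. If it does, each multiple cover of a fiber in it adds at least $4$ to $n$ and at most $1$ to the genus. So (c) holds.

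Finally, let $e\leq0$ and suppose that the dual graph is a tree. A multiple cover of a fiber is attached at both its points over $D$, so none occurs. A contracted tree would force two different $\Gamma_j$ through the same point of $D$. This is impossible, since they can be translated independently.
\end{proof}

\begin{rem}
For $e=-1$, this limit has a counterpart in the floor diagrams of \cite{BS}. The component $Z$ plays the role of the top \'etage, its nodes correspond to elevators, and the covers of fibers correspond to joints.\hfill$\blacklozenge$
\end{rem}

\subsection{Bringing the nodes together}

Let $e\leq0$. A \emph{comb} is a tame map consisting of $Z$ and of smooth simple components $\Gamma_1,\dots,\Gamma_v$, called its \emph{teeth}. Each $\Gamma_j$ is attached to $Z$ at one node $x_j$, and there are no other nodes.

\begin{lem}\label{lem-comb}
Let $\Sigma$ be a component of the locus in $M$ of combs with $v\geq2$ teeth. The teeth are general and independent in $\Sigma$, and $Z\to S$ is either constant or free.
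\end{lem}

\begin{proof}
The locus is given by the $v$ equations $t_{x_j}=0$. If $Z$ is not free, equality therefore holds in \eqref{eq-tame}, and the teeth are independent.

Suppose that $Z$ varies. If $w$ were ramified at every $x_j$, then $Z$ would not be free. The value $w(Z)$ would be a critical value on two independent teeth, and hence constant. So $w$ is unramified at some $x_j$. By Lemma \ref{lem-tail}, the equation $t_{x_j}=0$ then follows set-theoretically from the others. Thus $\codim\Sigma\leq v-1$. So $Z$ is free, and equality holds in \eqref{eq-tame}.
\end{proof}

In either case, $\Sigma$ is dense in a component of the space of all combs, or of all combs with the given $Z\to S$. So each tooth can be translated separately within the closure of $\Sigma$, and its node then moves over all of $Z$.

\begin{prop}\label{prop-comb}
Let $e\leq0$, $n\geq9$ and $g\geq2$. If $M$ contains a comb, then it contains a comb with one tooth, or $V$ has a nodal divisor.
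\end{prop}

\begin{proof}
Let $\Sigma$ be as in Lemma \ref{lem-comb}. It suffices to find a comb with $v-1$ teeth or a nodal divisor. Let $V_j$ be the Severi component of the tooth $\Gamma_j$.

Translate $\Gamma_2$ until $x_2$ reaches $x_1$ on $Z$. In the limit $\psi\in M$, a contracted rational curve meets $\Gamma_1$ and $\Gamma_2$, and it meets $Z$ at a node $y$. Let $\Sigma'$ be a component through $\psi$ of
$$M\cap\{t_y=t_{x_3}=\dots=t_{x_v}=0\}.$$
Define $\varepsilon$ for $\Sigma'$ as before. If $Z$ is free in $\Sigma'$, one equation is redundant by Lemma \ref{lem-tail}. So in all cases
\begin{equation}\label{eq-comb}
\codim\Sigma'\leq v-1-\varepsilon.
\end{equation}

\smallskip
\textbf{Case 1: The $V_j$ are not all equal to one family of dimension one.}
Order the teeth so that $V_1\neq V_2$ or $\dim V_1\geq2$. We can arrange that the translate of $\Gamma_2$ differs from $\Gamma_1$. This is clear if $\Gamma_1\notin\Lambda\cdot\Gamma_2$. Otherwise, by independence, this orbit is dense in $V_1$ and so has dimension two. There is then a one-parameter choice of the translation, and we take a general one. The translate also differs from the other teeth, by independence.

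So $\psi$ is tame. If a general point of $\Sigma'$ had a further node, \eqref{eq-tame} would give $\codim\Sigma'\geq v-\varepsilon$, against \eqref{eq-comb}. Hence this point is a comb with $v-1$ teeth.

\smallskip
\textbf{Case 2: All the $V_j$ are equal and of dimension one.}
The teeth are not fibers, since $g\geq2$. So they have genus one and $n(\Gamma_j)=1$. Thus $e=-1$ and $v=n\geq9$. The images of $\Gamma_1$ and $\Gamma_2$ may now coincide in $\psi$.

The estimate \eqref{eq-tame} still holds for $\Sigma'$, as we check on the subcurve attached at $y$. If this subcurve is reducible, its two elliptic components and their meeting point depend on at most two parameters, whether or not their images coincide. If it is smooth, it is birational or is a double cover of a member of $V_1$. In both cases it depends on at most three parameters. These are the bounds used in \eqref{eq-tame}.

So, as in Case 1, a general point of $\Sigma'$ has a smooth curve $\Gamma$ of genus two attached at $y$. If $\Gamma$ is birational, we have a comb with $v-1$ teeth.

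Otherwise, the proof of Lemma \ref{lem-comb} shows that $\Gamma$ is a general double cover, independent of the other teeth, and that $Z$ is constant or free. Let the two branch points of $\Gamma$ collide away from $Z$, in such a way that $\Gamma$ becomes a connected \'etale double cover with two conjugate points glued to a node $x$. Let $\Delta$ be a component of $M\cap\{t_x=0\}$ through the resulting map.

The node $y$ does not persist along $\Delta$. If it did, the one-nodal curve attached at $y$ would depend on at most two parameters, whether or not it is birational. The count \eqref{eq-tame} would then give $\codim\Delta\geq2$.

So at a general point of $\Delta$, the component carrying $x$ has absorbed $Z$. We claim that it is birational. This is clear if it has also absorbed a simple tooth. If not, it has $n=2$ and geometric genus two, so it could only be a double cover of a curve with $n=1$ and genus one. The curves of that kind in a given class form finitely many orbits of the compact group $\Lambda$. Hence they cannot specialize to a curve containing the image of $Z$, which proves the claim.

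The general point of $\Delta$ is therefore clean. As $x$ is non-separating, $\Delta$ is a nodal divisor by Lemma \ref{lem-clean}.
\end{proof}

\subsection{Induction on the genus}

\begin{proof}[Proof of Theorem \ref{thm-degA}]
Proposition \ref{prop-small} and Remark \ref{rem-cover} settle $g=2$, and also $g=3$ when $n\geq9$. For larger $g$ we use two observations.
\begin{enumerate}[label=(\arabic*)]
\item Suppose that a tame map in $M$ has a non-separating node $x$. By Lemma \ref{lem-types}, the equation $t_x=0$ gives either a nodal divisor, or a bridge divisor with a single main component.
\item Suppose that a divisor as in Lemma \ref{lem-types} has a single node, which is separating, and a main component whose Severi component has a nodal divisor. Specialize this component to a general point of that divisor, keeping any other main component general. By properness we get a point of $M$. The old node stays away from the new one, or else they meet on a contracted rational curve with three special points. In both cases the limit is tame and has a non-separating node.
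\end{enumerate}

\smallskip
\textbf{The case $e\geq1$, $g\geq3$.}
There are no flat curves. In the map of Proposition \ref{prop-split}, some $\Gamma_j$ is horizontal, because a fiber is attached only once and $g\geq2$. Let $x$ be a node on this $\Gamma_j$. The equation $t_x=0$ gives a divisor with a single horizontal node. If the node is non-separating, we are done. Otherwise one of the two components has genus between $2$ and $g-1$. We conclude by induction, (2) and (1).

\smallskip
\textbf{The case $e\leq0$, $g\geq4$.}
By Propositions \ref{prop-split} and \ref{prop-comb} and by (1), the space $M$ has a nodal divisor, a tail divisor, or a bridge divisor with a single main component.

For a tail divisor, the main component has genus $g-1$ and the same $n$. Induction, (2) and (1) lead to one of the other two cases.

For a bridge divisor, the main component has genus $g-2\geq2$ and the same $n$. By induction it specializes to a clean irreducible curve with a node $x$. Since $Z$ is free, we can keep it in general position. We get a tame map in $M$ with the non-separating node $x$, and $x$ does not lie on $Z$. All nodes of a bridge divisor lie on $Z$, so (1) now gives a nodal divisor.
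\end{proof}

\section{Components of Severi varieties}\label{sec-components}

\subsection{Primitive curves}

By adjunction, a smooth curve of class $\beta$ has $\nu(d-1)$ branch points.

\begin{theo}\label{thm-primitive}
Assume (A) or (B), and let $d\geq2$. Then $V_g(\beta)$ has a primitive component if and only if $2\leq2r\leq\nu(d-1)$. This component is unique. Its general member is nodal, and the monodromy acts on the nodes as the full symmetric group.
\end{theo}

\begin{proof}
The inequalities are clearly necessary. When they hold, we obtain primitive curves by smoothing $r-1$ nodes of a general member of $V_1^\st$. By Proposition \ref{prop-monodromy}, all choices of nodes give the same component, and the remaining nodes are permuted arbitrarily. By Lemma \ref{lem-clean}$(iii)$, it remains to show that $V_1^\st\subset\overline V$ for every primitive component $V$.

\smallskip
\textbf{Under (A).}
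By repeated use of Theorem \ref{thm-degA}, the closure $\overline V$ contains a component of genus two. Choose one whose maximal \'etale subcover $B_2$ has least degree. The component $V$ is obtained by smoothing a set $J$ of nodes of its general member.

Suppose that $B_2\neq B$. Since $V$ is primitive, the two branches of some node in $J$ lie over different points of $B_2$. Smoothing this node gives a component of genus three in $\overline V$, whose cover $B_3$ has smaller degree. By Proposition \ref{prop-small}$(ii)$, applied over $B_3$, its closure contains a component of genus two with cover $B_3$. This contradicts the choice of $B_2$. So $B_2=B$, and the chosen component is $V_1^\st$.

\smallskip
\textbf{Under (B).}
By Theorem \ref{thm-degB} and Lemma \ref{lem-clean}$(ii)$, the closure $\overline V$ contains a Severi component, or the sums of members of two, with two fewer branch points in total. All these curves are horizontal. We repeat the step on each component that still has branch points.

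We arrive at a curve $X\in\overline V$ whose components are general and independent, and whose normalization $B_0$ is \'etale over $B$, possibly disconnected. Each component has $n\geq4$, or is a section with $n=3$. So $X$ is nodal by Lemma \ref{lem-dim}$(iii)$, and $V$ is obtained by smoothing a set $J$ of its nodes.

We choose nodes $x_1,x_2,\ldots\in J$ as follows. Let $C_j$ be the curve obtained from $B_0$ by gluing the branches of $x_1,\dots,x_j$. Let $B_j$ be its maximal \'etale subcover, taken on each connected component. If $B_j\neq B$, some node $x_{j+1}\in J$ has its branches over different points of $B_j$, because the curves in $V$ are connected and primitive. The degree of $B_j$ drops at each step. So we reach $B_l=B$ for some $l$ with $1\leq l\leq d-1$.

The sections of the pullback of $L$ to $B_j$ satisfy the gluing conditions at $x_1,\dots,x_j$. They separate the fibers of $B_j\to B$, so one of them fails the condition at $x_{j+1}$. The $l$ gluing conditions are therefore independent, and the pullback of $L$ to $C_l$ has no $H^1$. Smoothing $x_1,\dots,x_l$ thus gives standard curves, and $V_l^\st\subset\overline V$. Proposition \ref{prop-chain} gives $V_1^\st\subset\overline V$.
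\end{proof}

\subsection{All components}

\begin{theo}\label{thm-components}
Assume (A) or (B), and let $r\geq0$. The maximal \'etale subcover gives a bijection between the irreducible components of $V_g(\beta)$ and the isomorphism classes of connected \'etale covers of $B$ whose degree $c$ divides $d$ and satisfies
$$c=d\ \text{ if } r=0,\qquad\qquad 2r\leq\nu\left(\frac dc-1\right)\ \text{ if } r>0.$$
\end{theo}

\begin{proof}
By Remark \ref{rem-cover}, we have to find the primitive components of degree $d/c$ on each $S'$. For $c<d$, this is Theorem \ref{thm-primitive}.

For $c=d$, the curves are sections of $S'$, so $r=0$. The bundle $f^*L(Y)$ or $W$ on $B'$ is non-special. The sections thus form an open subset of a vector bundle over $\Sym^kB'$, or of a projective bundle over a component of $\operatorname{Pic}B'$. This subset is non-empty, because $f^*L$ is non-special in the first case and $W$ is globally generated in the second.
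\end{proof}

\begin{expl}\label{ex-hyp}
Let $h=1$, $S=B\times\PP^1$ and $(d,n,g)=(3,4,3)$. The curves have degree two over $\PP^1$, so they are hyperelliptic. Their eight Weierstrass points lie over a coset of the $2$-torsion subgroup $B[2]$.

Take a simply branched triple cover $\PP^1\to B/{\pm1}$, branched at two of the four branch points of $B\to B/{\pm1}$ and at two general points. The normalized fiber product with $B$ has genus $3$. It is primitive because $3$ is prime, and birational to its image in $S$ because $2$ and $3$ are coprime. Its Weierstrass points are distributed over $B[2]$ as $(3,3,1,1)$.

The difference of the two points that carry three Weierstrass points is locally constant in families, and it can be any non-zero element of $B[2]$. So there are at least three primitive components, and a lower bound on $n$ is needed in (A).\hfill$\lozenge$
\end{expl}

\end{document}
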